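\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,fullpage}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\qed}{\hfill \ensuremath{\Box}}
\newenvironment{proof}{\noindent {\bf Proof:}\ }{\qed \par\vskip 4mm\par}
\newcommand{\REAL}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Strong Coresets for $k$-Median in Every Metric:\\ When Does the Dimension Go Away?}
\author{Claude}
\date{Autonomous unpublished manuscript}
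\maketitle

\begin{abstract}
We determine which metric spaces have strong coresets for $k$-median and $k$-means of size independent of the input. They are exactly the spaces whose distance functions have finite fat-shattering dimension $F(\delta)$ at every relative margin $\delta$. For sums of $z$-th powers of distances, sensitivity sampling gives coresets of size $\tilde O(k\eps^{-2}\sup_{\delta\ge\Omega(\eps)}\delta^{2-z}F(\delta))$, and no construction can use fewer than $\Omega(F(O(\eps)))$ points. For large $k$ the upper bound is tight in every metric space, once $O(\log(k/\eps))$ real coordinates are added to the space.

We also obtain dimension-independent coresets in $\ell_p$ for $p>2$, and we find the optimal size for $k$-median and $k$-means in every $\ell_p$, $p<\infty$, for all $k$ and $\eps$. For $k$-median it is $\tilde\Theta(k\eps^{-q}+\min\{k^{2q/(q+1)}\eps^{-2},k\eps^{-q-1}\})$, where $q=\max\{2,p\}$. In contrast, the dimension cannot be removed for Schatten $p$-norms with $p\ne2$, nor for certain norms that are arbitrarily close to Euclidean.
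\end{abstract}

\section{Introduction}

A coreset is a small weighted sample that can stand in for a data set in an optimization problem. In $(k,z)$-clustering the data are points $x_1,\dots,x_n$ of a metric space $M$. A query is a set $C\subseteq M$ of at most $k$ centers, and its cost is $\sum_i\dist(x_i,C)^z$. The case $z=1$ is $k$-median and the case $z=2$ is $k$-means. A {\it strong coreset} is a weighted subset of the input that preserves the cost of all queries at once, up to a factor $1\pm\eps$.

Since every query is covered, one can run any clustering algorithm on the coreset in place of the input. Coresets of different data sets can also be merged, which leads to streaming and distributed algorithms. These uses are most effective when the size depends on $k$ and $\eps$ alone.

In Euclidean space the early constructions \cite{HM04,C09,LS10,FL11} grew with the dimension. Feldman, Schmidt and Sohler \cite{FSS13} removed this dependence for $k$-means. Sohler and Woodruff \cite{SW18} removed it for $k$-median, by projecting onto a subspace of dimension $\poly(k/\eps)$ and recording the projection distances in an additional coordinate. Later work \cite{HV20,BJKW21,CSS21,CLSS22,CLSSS22,HLW24}, completed by Hu, Huang, Li and Xu \cite{HHLX26}, showed that the optimal Euclidean size is $\tilde\Theta(\min\{k^{(2z+2)/(z+2)}\eps^{-2},k\eps^{-z-2}\})$.

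In general finite metrics a factor $\log|M|$ is unavoidable \cite{BBH20}. Constant size is known for doubling metrics \cite{HJLW18,CSS21}, for graphs of bounded treewidth \cite{BBH20} or with an excluded minor \cite{BJKW21}, and for metrics whose balls have bounded VC-dimension \cite{CDRSS25}. None of these conditions holds in Hilbert space, so none explains the Euclidean result. Even $\ell_p$ was not understood. For $p<2$ an embedding reduces the problem to Euclidean clustering with exponent $2z/p$ \cite{HV20,JKLZ24}, which gives $\tilde O(\min\{k^{3/2}\eps^{-2},k\eps^{-4}\})$ for $k$-median in $\ell_1$. For $p>2$ we know of no dimension-independent bound, except in the case $k=1$, $z=p$, which follows from \cite{WY24}.

Braverman, Jiang, Krauthgamer and Wu \cite{BJKW21} posed the general question: under what conditions on the metric does $k$-median have coresets whose size depends only on $k$ and $\eps$?

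\subsection{Our Contributions}

We answer this question with a condition that is necessary and sufficient. Call a set of points $\delta$-shattered if, by moving one center that stays within distance $L$ of all of them, we can put each distance independently above or below a threshold, with margin $\delta L$. Let $F(\delta)$ be the largest size of such a set, over all $L$. This is a scale-free version of the fat-shattering dimension of learning theory \cite{KS94,ABCH97}. Theorem \ref{thm:main} shows that in every metric space the optimal coreset size $N$ satisfies
$$
\frac{F(\kappa\eps)-1}{2}\ \le\ N\ \le\ \tilde O\Big(\frac{k}{\eps^2}\,\sup_{\delta\ge\eps/\kappa}\delta^2\min\{k,\delta^{-z}\}F(\delta)\Big),
$$
where $\kappa$ depends only on $z$. So constant size coresets exist if and only if $F$ is finite, and then their size is nearly linear in $k$. Moreover, one standard algorithm works whenever any construction does: for $k$-median and $k$-means, sensitivity sampling needs only $\tilde O(k/\eps^2)$ times as many points as the best {\it $1$-median} coresets of accuracy $\Theta(\eps)$. The known bounds for doubling metrics and for bounded VC-dimension follow in a few lines.

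The upper bound is the right one for every function $F$ that occurs. If we add $O(\log(k/\eps))$ real coordinates to {\it any} metric space, it becomes tight for large $k$, up to logarithmic factors and a constant factor in $\eps$ (Theorem \ref{thm:tight}).

For $\ell_p$ we obtain the optimal size for all $k$ and $\eps$. With $q=\max\{2,p\}$ and $1\le z\le q$, it is
$$
\tilde\Theta\Big(k\eps^{-q}+\min\big\{k^{2-\frac{2}{q+z}}\eps^{-2},\ k\eps^{-q-z}\big\}\Big)
$$
(Theorem \ref{thm:lp}). The case $p=2$ is the known result. For $k$-median in $\ell_1$ the bound improves to $\tilde\Theta(\min\{k^{4/3}\eps^{-2},k\eps^{-3}\})$, and the upper bound holds in all metrics of negative type. Finally, Theorem \ref{thm:norms} gives norms for which the dimension stays. For the trace norm, even a size polylogarithmic in the dimension is impossible.

As in \cite{CLSS22,HLW24,HHLX26}, the lower bounds concern weighted subsets of the input. They do not cover summaries that use new points.

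\subsubsection{Nets and Sampling}

The algorithm is the sensitivity sampling of \cite{LS10,FL11}, and our analysis follows the chaining scheme developed in \cite{CLSS22,CLSSS22,HLW24,BCPSS24}. Every point has an {\it anchor}, its nearest center in an approximate solution. If the query is $R$ times farther from the point than the anchor is, then subtracting the cost of the anchor leaves only a $1/R$ fraction of the cost of the point. To control this remainder we need small nets for the vectors of distances between a center and the sample.

We get these nets from a covering theorem of Alon, Ben-David, Cesa-Bianchi and Haussler \cite{ABCH97}, in which no ambient dimension appears. The obstacle is that each sample point needs accuracy relative to its own scale, whereas $F$ describes one scale at a time. However, a single center matters on only $O(\log(1/\delta))$ scales. On smaller scales it is too far away, and on larger ones it can be replaced by a sample point. A related observation underlies the layering of \cite{CDRSS25}. Here it enters only the analysis.

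\subsubsection{Lower Bounds}

A shattered set is a hard instance for one center, much like the instances of \cite{BBH20,CLSS22}. For the matching bound we use the Euclidean layout of Huang, Li and Wu \cite{HLW24}, together with the four-wise independent signs that \cite{HHLX26} added to it. There, orthogonal directions let one center move slightly toward any chosen subset of the clusters. We replace these directions by an arbitrary shattered set.

The difficulty is that the Euclidean proofs use exact formulas for distances, while shattering gives only inequalities. We first pass to a subset on which the small distances are almost fixed. We then compare two queries that differ only by deleting some centers. The unknown distances then enter the difference only through positive coefficients.

\subsubsection{Coreset Construction for $\ell_p$}

We show that $F(\delta)=\Theta(\delta^{-q})$ in $\ell_p$, which settles the case of large $k$. For $p>2$ there is no embedding into Hilbert space to rely on. We bound a Rademacher average directly, using a Lagrange multiplier to split the supremum over centers into one-dimensional problems. For small $k$ it is cheaper to list the distances from a center to the relevant anchors, as in \cite{CLSSS22,HLW24}. The same Rademacher bound controls the difference between a point and its anchor.

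\subsubsection{Outline}

Section \ref{sec:prelim} contains definitions and tools. Section \ref{sec:sampling} analyzes the algorithm in terms of nets. Section \ref{sec:general} treats general metrics, and Section \ref{sec:norms} treats $\ell_p$ and other norms.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,\dist)$ is a metric space with at least two points, and $B(o,L)$ is the closed ball of radius $L$ around $o$. An input is a finite set $P\subseteq M$ with positive weights $\mu$. For $C\subseteq M$ with $1\le|C|\le k$ and weights $w\ge0$ on $P$, let
$$
\cost(C)=\sum_{x\in P}\mu(x)\dist(x,C)^z,\qquad \err(C)=\sum_{x\in P}(w(x)-\mu(x))\dist(x,C)^z,
$$
and let $\opt=\inf_C\cost(C)$. The weights $w$ form an {\it $\eps$-coreset} if $|\err(C)|\le\eps\,\cost(C)$ for all such $C$. Its size is the size of the support of $w$. We write $N_{k,z}(M,\eps)$ for the supremum, over all inputs, of the smallest size of an $\eps$-coreset.

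The exponents $z,p\in[1,\infty)$ are fixed. The constants in $\lesssim$, $O(\cdot)$ and $\Omega(\cdot)$ depend only on them, as does the sufficiently large constant $\kappa$. We assume that $\eps$ is below a small constant. In $\tilde O(X)$ and $\tilde\Omega(X)$ we hide a factor polynomial in $\log(X/\eps)$. Logarithms are to base $2$, and $\sigma_1,\sigma_2,\dots$ are independent uniform signs.

\begin{definition}
Points $x_1,\dots,x_n\in M$ are {\it $\delta$-shattered} if there are $L>0$, thresholds $t_1,\dots,t_n$ and centers $c_I\in M$, one for each $I\subseteq[n]$, such that
$$
\dist(x_i,c_I)\le t_i-\delta L\quad(i\in I),\qquad t_i+\delta L\le\dist(x_i,c_I)\le L\quad(i\notin I).
$$
We write $F(\delta)=F_M(\delta)$ for the supremum of such $n$.
\end{definition}

Note that $\delta L\le t_i\le L$. The function $F$ is non-increasing, at least $1$ for $\delta\le1/2$, and $0$ for $\delta>1/2$.

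An {\it $\eta$-net} for $V\subseteq\REAL^m$ is a set that approximates every vector of $V$ within $\eta$ in all coordinates. Its {\it entropy} is the logarithm of its size. We say that $V$ shatters a set $S$ of coordinates with margin $\eta$ if there are thresholds $t_i$ such that, for each $I\subseteq S$, some $v\in V$ has $v_i\le t_i-\eta$ on $I$ and $v_i\ge t_i+\eta$ on $S\setminus I$. Choosing $I=\{i:\sigma_i=-1\}$ shows that in this case
\begin{equation}\label{eqn:rad}
\E\sup_{v\in V}\sum_{i\in S}\sigma_iv_i\ge\eta|S|.
\end{equation}

\begin{fact}(\cite{ABCH97}, see Theorem 12.8 of \cite{AB99})\label{fact:net}
Let $V\subseteq[-b,b]^m$ and $0<\eta\le b$. If $V$ shatters no more than $f$ coordinates with margin $\eta/4$, then $V$ has an $\eta$-net of entropy $O((1+f)\log^2(2mb/\eta))$.
\end{fact}

The next two claims are used only for lower bounds, and are proved in the Appendix.

\begin{claim}\label{claim:exact}
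Let $1\le n_0\le F_M(\delta)$ and $\gamma=2^{-p}\delta$. After scaling the metric, there are points $x_1,\dots,x_h$ with $n_0/\log^3(2n_0/\delta)\lesssim h\le n_0$, numbers $\beta_a\in[0,1]$, and centers $c_I$ for $I\subseteq[h]$, such that
$$
\beta_a\le\dist(x_a,c_I)^p\le\beta_a+\gamma/4\quad(a\in I),\qquad\dist(x_a,c_I)^p\ge\beta_a+\gamma\quad(a\notin I).
$$
\end{claim}

For a sign vector $y$ and a set $U$ of coordinates, let $s_U(y)$ be the number of entries $-1$ of $y$ in $U$.

\begin{claim}\label{claim:codes}
For every $b$ there are $v_1,\dots,v_b\in\{\pm1\}^{D_1}$, with $D_1=O(\log 2b)$, any two of which differ in at least $D_1/4$ places. For every $n$ there are distinct $y_1,\dots,y_n\in\{\pm1\}^{D_2}$, with $D_2=O(\log2n)$, such that for all $\xi\in\REAL^n$ and a uniformly random $U\subseteq[D_2]$,
$$
\E\Big|\sum_i\xi_i(-1)^{s_U(y_i)}\Big|\ge\|\xi\|_2/\sqrt3 .
$$
\end{claim}

\section{Nets and Sampling}\label{sec:sampling}

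We use the following algorithm in every metric space.

\begin{algorithm}[H]
\caption{Sensitivity Sampling}
\begin{algorithmic}[1]
\Procedure{Sample}{$P,\mu,k,m$}
\State Find $A\subseteq P$ with $K=|A|=O(k)$ and $T=\cost(A)=O(\opt)$
\State Let $a(x)$ be a nearest point of $A$ to $x$, and let $\rho(x)=\dist(x,a(x))$
\State Let $\mu_a$ be the weight of the cluster $\{x:a(x)=a\}$
\State If $T=0$, return $A$ with the weights $\mu_a$
\State Draw $x_1,\dots,x_m$ independently from $\pi(x)=\frac{\mu(x)}{2}\big(\frac{\rho(x)^z}{T}+\frac{1}{K\mu_{a(x)}}\big)$
\State \Return the points $x_i$ with weights $w_i=\mu(x_i)/(m\pi(x_i))$
\EndProcedure
\end{algorithmic}
\end{algorithm}

A suitable $A$ exists, since we can move the centers of a near-optimal solution to their nearest input points. One can find such a set with constant probability and $O(|P|k)$ distance evaluations by $D^z$-sampling $2k$ centers \cite{W16}. Below we regard $A$ as fixed and assume $T>0$.

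\subsection{From nets to coresets}

An {\it $(R,J)$-configuration} is a list of points $x_i$ with anchors $a_i$, where the anchors take at most $J$ distinct values and $\rho_i=\dist(x_i,a_i)>0$. Put $L_i=2R\rho_i$. A center $c$ is {\it admissible} if $\dist(a_i,c)\ge(R-1)\rho_i$ for all $i$, and its {\it vector} is $(\min\{\dist(x_i,c)/L_i,1\})_i$.

We call a function $H(R,J,\delta)\ge1$ an {\it entropy bound} for $M$ if the following holds for all $R,J,m\ge1$ and $0<\delta\le1/R$. In every $(R,J)$-configuration with at most $m$ points, the vectors of the admissible centers have a $\delta$-net of entropy $O(H(R,J,\delta)\log^3(2m/\delta))$.

\begin{lemma}(Sampling Lemma)\label{lem:sampling}
Let $H$ be an entropy bound for $M$, and let
$$
H^*=\sup\big\{\delta^2\min\{R^z,k/J\}\,H(R,J,\delta)\ :\ R,J\ge1,\ \eps\le\delta\le1/R\big\}.
$$
If $m\ge k\eps^{-2}H^*\log^9(2m/\eps)$, then {\sc Sample} returns an $O(\eps)$-coreset with probability at least $9/10$. In particular, $m=\tilde O(k\eps^{-2}H^*)$ samples suffice.
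\end{lemma}

\begin{proof}
Note that $H^*\ge1$. Write $a_i=a(x_i)$ and $\rho_i=\rho(x_i)$. The definition of $\pi$ gives
\begin{equation}\label{eqn:weights}
w_i\rho_i^z\le 2T/m,\qquad w_i\le2K\mu_{a_i}/m.
\end{equation}
For a query $C$ let $\Delta_a=\dist(a,C)$. Let $\Psi=\Psi(C)$ be $T+\sum_a\mu_a\Delta_a^z$, rounded up to $T$ times a power of $2$. Since $\Delta_{a(x)}\le\rho(x)+\dist(x,C)$ and $T\lesssim\cost(C)$, we have $\Psi\lesssim\cost(C)$. By Markov's inequality it suffices to show that $\E\sup_C|\err(C)|/\Psi(C)\lesssim\eps$.

{\it Subtracting the anchors.} Let $\hat\mu_a$ be the sampled weight in the cluster of $a$, and let $g_C(x)=\dist(x,C)^z-\Delta_{a(x)}^z$. Then
$$
\err(C)=\sum_a(\hat\mu_a-\mu_a)\Delta_a^z+\Big(\sum_iw_ig_C(x_i)-\sum_x\mu(x)g_C(x)\Big).
$$
The ratio $\hat\mu_a/\mu_a$ has mean $1$ and is a sum of independent terms in $[0,2K/m]$. As $m\gtrsim K\eps^{-2}\log2K$, Bernstein's inequality gives $\E\max_a|\hat\mu_a/\mu_a-1|\lesssim\eps$. This handles the first sum. It also shows that $\Lambda=1+\max_a\hat\mu_a/\mu_a$ has $\E\Lambda\lesssim1$.

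For the second part, define $f_C\in\REAL^m$ by $f_C(i)=w_ig_C(x_i)/\Psi$. By symmetrization it is enough to prove that, for every fixed sample,
\begin{equation}\label{eqn:goal}
\E_\sigma\sup_C|\langle\sigma,f_C\rangle|\lesssim\eps\Lambda.
\end{equation}
We drop the indices with $\rho_i=0$, for which $f_C(i)=0$.

{\it Classifying the sample.} Given $C$, let $R_i$ be the power of $2$ with $R_i\le1+\Delta_{a_i}/\rho_i<2R_i$. Rank the anchors by decreasing $\mu_a\Delta_a^z$, and let $J_i$ be the power of $2$ such that the rank of $a_i$ lies in $[J_i,2J_i)$. Put $L_i=2R_i\rho_i$ and $\alpha_i=w_iL_i^z/\Psi$. Then
\begin{equation}\label{eqn:f}
f_C(i)=\alpha_i\Big[\big(\dist(x_i,C)/L_i\big)^z-\big(\Delta_{a_i}/L_i\big)^z\Big].
\end{equation}
Both ratios lie in $[0,1]$, and they differ by at most $1/(2R_i)$. Hence $|f_C(i)|\lesssim\alpha_i/R_i$. We also have $L_i\le2(\Delta_{a_i}+\rho_i)$, $\mu_{a_i}\Delta_{a_i}^z\le\Psi/J_i$ and $J_i\le K$. With (\ref{eqn:weights}) this gives
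\begin{equation}\label{eqn:alpha}
\sum_i\alpha_i\lesssim\Lambda,\qquad\alpha_i\lesssim\frac{R_i^z\,T}{m\Psi}\le\frac{R_i^z}{m},\qquad\alpha_i\lesssim\frac{T+K\mu_{a_i}\Delta_{a_i}^z}{m\Psi}\lesssim\frac{k}{J_im}.
\end{equation}
The indices with $R_i>1/\eps$ contribute $O(\eps\Lambda)$ to $\|f_C\|_1$, so we may drop them. If $\Psi>T\eps^{-z-1}$, the remaining indices contribute $O(\eps)$. We may therefore consider only queries with $\Psi\le T\eps^{-z-1}$, which leaves $O(\log(1/\eps))$ values of $\Psi$.

{\it Building nets.} Fix powers of two $R\le1/\eps$ and $J\le K$, and let $Q=\{i:R_i=R,\ J_i=J\}$. Within each cluster, $Q$ is an interval in the order of the $\rho_i$. So $Q$ takes at most $(m^2+1)^K$ values as $C$ varies.

Fixing $Q$ and $\Psi$ fixes $L_i$ and $\alpha_i$ for $i\in Q$. These points form an $(R,J)$-configuration in which every $c\in C$ is admissible. The vector $(\dist(x_i,C)/L_i)_{i\in Q}$ is the coordinatewise minimum of the vectors of the at most $k$ centers. It can therefore be approximated within $\delta$ by the minimum of $k$ net vectors, which we may take to have entries in $[0,1]$. Next, round the numbers $\Delta_{a_i}/L_i$ down to multiples of $\delta$. As a function of $\Delta_a$, the rounded entries in the cluster of $a$ change at most $m/\delta$ times, so there are at most $(m/\delta+1)^K$ outcomes.

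We substitute these approximations into (\ref{eqn:f}) and take the union over $Q$ and $\Psi$. For $\eps\le\delta\le1/R$ we obtain a set $\mathcal N_\delta$ of entropy $O(kH(R,J,\delta)\log^3(2m/\eps))$ with the following property. For each $C$ it contains a vector $f_{C,\delta}$, supported on $Q$, with $|f_C(i)-f_{C,\delta}(i)|\lesssim\delta\alpha_i$ for all $i\in Q$. For $\delta=1/R$ we may take $f_{C,\delta}=0$.

{\it Chaining.} Let $\delta_0\in[\eps,2\eps)$ be a power of $2$. Write the restriction of $f_C$ to $Q$ as the sum of the increments $f_{C,\delta}-f_{C,2\delta}$, for $\delta=1/(2R),1/(4R),\dots,\delta_0$, plus a remainder. For a given $C$ the sets $Q$ of different pairs $(R,J)$ are disjoint. So all remainders together have $\ell_1$-norm $O(\eps\sum_i\alpha_i)=O(\eps\Lambda)$.

For fixed $(R,J,\delta)$ there are at most $|\mathcal N_\delta||\mathcal N_{2\delta}|$ increments. By (\ref{eqn:alpha}), each has Euclidean norm $O(\delta\sqrt{\Lambda\min\{R^z,k/J\}/m})$. A finite set $V$ of vectors of norm at most $r$ satisfies $\E\max_{v\in V}|\langle\sigma,v\rangle|\lesssim r\sqrt{\log2|V|}$. Thus these increments contribute
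$$
O\Big(\sqrt{\Lambda kH^*\log^3(2m/\eps)/m}\Big)=O\big(\eps\Lambda/\log^3(2m/\eps)\big).
$$
There are $O(\log^3(2m/\eps))$ triples $(R,J,\delta)$, and (\ref{eqn:goal}) follows.
\end{proof}

\subsection{Reduction to a single scale}

The lengths $L_i$ in a configuration are arbitrary. The next lemma shows that it is enough to build nets at one scale and inside one ball.

\begin{lemma}\label{lem:scale}
Let $x_1,\dots,x_m\in M$, $L_1,\dots,L_m>0$, $Y\subseteq M$ and $0<\delta\le1$. For $o\in M$ and $L>0$ let
$$
G(o,L)=\{i:L\le L_i<2L,\ \dist(x_i,o)\le3L\}.
$$
Suppose that for all $o$ and $L$ the vectors $(\dist(x_i,c))_{i\in G(o,L)}$, $c\in Y\cap B(o,L)$, have a $\delta L$-net of entropy at most $E$. Then the vectors $(\min\{\dist(x_i,c)/L_i,1\})_{i\le m}$, $c\in Y$, have a $\delta$-net of entropy at most $\log(m+1)+E\log(2/\delta)$.
\end{lemma}

\begin{proof}
Fix $c\in Y$. If $\dist(x_i,c)>L_i$ for all $i$, then all entries are $1$. Otherwise, among the indices with $\dist(x_i,c)\le L_i$, choose $j$ with the smallest $L_j$, and let $o=x_j$. This step has $m+1$ outcomes.

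If $L_i<L_j$, the $i$-th entry is $1$. If $L_i\ge L_j/\delta$, replacing $c$ by $o$ changes the entry by at most $\delta$. The other lengths lie in at most $\log(2/\delta)$ intervals $[L,2L)$ with $L\in\{L_j,2L_j,4L_j,\dots\}$. For each of them $c\in B(o,L)$. If $L_i\in[L,2L)$ and $i\notin G(o,L)$, then $\dist(x_i,c)>2L$ and the entry is $1$. The entries in $G(o,L)$ are determined within $\delta$ by one vector of the assumed net.
\end{proof}

\begin{corollary}\label{cor:entropy}
In every metric space with finite $F$, $H(R,J,\delta)=F(\delta/16)$ is an entropy bound.
\end{corollary}

\begin{proof}
All distances in the hypothesis of Lemma \ref{lem:scale} are at most $4L$. So at most $F(\delta/16)$ coordinates are shattered with margin $\delta L/4$, and Fact \ref{fact:net} gives $E\lesssim F(\delta/16)\log^2(2m/\delta)$.
\end{proof}

\section{Coresets for General Metrics}\label{sec:general}

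\subsection{The characterization}

\begin{lemma}\label{lem:converse}
We have $N_{k,z}(M,\eps)\ge(F(\kappa\eps)-1)/2$. If $M$ is a normed space, then $N_{k,z}(M,\eps)\ge k(F(\kappa\eps)-1)/2$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be $\delta$-shattered, where $\delta=\kappa\eps$ and $n\ge2$, and let $t_1$ be the smallest threshold. The center $c_{[n]}$ shows that $\dist(x_i,x_1)\le t_i+t_1$. Hence $\dist(x_i,c_I)\le3t_i$ whenever $1\in I$. Take the input $x_2,\dots,x_n$ with $\mu(x_i)=t_i^{-z}$. Every $c_I$ with $1\in I$ then has cost at most $3^z(n-1)$.

Suppose an $\eps$-coreset $w$ omits at least half of the input. Let $\xi_i=w(x_i)/\mu(x_i)-1$, $I=\{1\}\cup\{i:\xi_i<0\}$ and $I'=\{1\}\cup\{i:\xi_i\ge0\}$. Since $L\ge t_i$ and $(1+\delta)^z-(1-\delta)^z\ge2\delta$,
$$
\err(\{c_I\})-\err(\{c_{I'}\})\ge2\delta\sum_{i\ge2}|\xi_i|\ge\delta(n-1).
$$
The left side is at most $2\eps\,3^z(n-1)$, a contradiction for $\kappa>2\cdot3^z$. In a normed space, take $k$ translates of this input that are far apart, use one center for each, and add up the same inequalities.
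\end{proof}

\begin{theorem}(Strong Coresets in Every Metric)\label{thm:main}
For every metric space $M$ and every $k\ge1$,
$$
\frac{F(\kappa\eps)-1}{2}\ \le\ N_{k,z}(M,\eps)\ \le\ \tilde O\Big(\frac{k}{\eps^2}\sup_{\delta\ge\eps/\kappa}\delta^2\min\{k,\delta^{-z}\}F(\delta)\Big),
$$
and {\sc Sample} attains the upper bound with probability at least $9/10$. Consequently,
$$
N_{k,z}(M,\eps)\le\tilde O\big(k\,\eps^{-\max\{2,z\}}\,N_{1,1}(M,\eps/\kappa^2)\big),
$$
and the following are equivalent:
\begin{enumerate}
\item $F(\delta)$ is finite for all $\delta>0$.
\item For some $k$ and $z$, $N_{k,z}(M,\eps)$ is finite for all $\eps>0$.
\item For all $z$ and $\eps$, $N_{k,z}(M,\eps)$ is at most $k\log^{O(1)}(2k)$ times a constant independent of $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
The lower bound is Lemma \ref{lem:converse}. For the upper bound, insert Corollary \ref{cor:entropy} into Lemma \ref{lem:sampling}, use $R\le1/\delta$ and $J\ge1$, and rescale $\eps$ by a constant. The supremum is $O(\eps^{-\max\{0,z-2\}}F(\eps/\kappa))$, and $F(\eps/\kappa)\le2N_{1,1}(M,\eps/\kappa^2)+1$ by the lower bound. This gives the second inequality. The upper bound shows that 1 implies 3, which trivially implies 2. The lower bound shows that 2 implies 1.
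\end{proof}

\begin{remark}
The constants do not depend on $M$, so the theorem also applies to classes of metric spaces, with $F$ the supremum over the class. The proofs allow inputs to be restricted to a set $X\subseteq M$ and centers to a set $Y\subseteq M$. In that case $F$ counts points of $X$ shattered by centers in $Y$.
\end{remark}

\begin{remark}
The $2^n$ centers that shatter $n$ points lie in a ball of radius $L$ and are pairwise at least $2\delta L$ apart. Hence $F\le\log|M|$, and $F(\delta)\lesssim D\log(2/\delta)$ in doubling dimension $D$. Theorem \ref{thm:main} then gives size $\tilde O(kD\eps^{-2})$ for $z\le2$ and $\tilde O(kD\min\{k^{1-2/z}\eps^{-2},\eps^{-z}\})$ for $z>2$, as in \cite{CSS21,HHLX26}.

If balls have VC-dimension $V$, then $F(\delta)\lesssim V/\delta$, because points whose thresholds lie in a common interval of length $\delta L$ are shattered by balls. This gives size $\tilde O(kV\eps^{-2}\min\{k^{1-1/z},\eps^{1-z}\})$, which recovers the bound of \cite{CDRSS25} with $k^{1-1/z}$ in place of $k$ in the minimum.
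\end{remark}

\subsection{A matching lower bound}

The upper bound cannot be tight in a space with too little room, such as a space with two points. We show that a few additional coordinates provide enough room. Let $M\oplus\ell_p^D$ be $M\times\REAL^D$ with the distance $(\dist(x,x')^p+\|u-u'\|_p^p)^{1/p}$.

\begin{lemma}\label{lem:lower}
Let $\kappa\eps\le\delta\le1/2$, $1\le n_0\le F_M(\delta)$, $k\ge10n_0\delta^{-z}$ and $D\ge\kappa\log(k/\eps)$. Then
$$
N_{k,z}(M\oplus\ell_p^D,\eps)=\tilde\Omega\big(k\,n_0\,\delta^{2-z}\eps^{-2}\big).
$$
\end{lemma}

\begin{proof}
Take $x_a,\beta_a,c_I,h$ and $\gamma=2^{-p}\delta\le1/4$ from Claim \ref{claim:exact}. Set
$$
G=\lceil\delta^{-z}\rceil,\qquad b=Gh,\qquad\nu=\lfloor k/(5Gh)\rfloor\ge1.
$$
Let $n\ge1$ be the largest integer with $\sqrt n\log^2(2n)\le\delta/(\kappa\eps)$. Take $v_1,\dots,v_b$ and $y_1,\dots,y_n$ from Claim \ref{claim:codes}. We will use $D_1+D_2+2\le D$ coordinates. Let $\lambda_1=4\gamma$ and $\lambda_2=\gamma/4$. Since $(1+\theta)^p-(1-\theta)^p\ge2\theta$ on $[0,1]$, there are $\theta_l\in(0,\lambda_l/2]$ with $(1+\theta_l)^p-(1-\theta_l)^p=\lambda_l$ for $l=1,2$.

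{\it The input.} For $g\in[\nu G]$, $a\in[h]$, $j\in[b]$ and $i\in[n]$ we take the point
$$
\big(x_a;\ \theta_1D_1^{-1/p}v_j;\ \theta_2D_2^{-1/p}y_i;\ 0;\ gW\big)
$$
with weight $1$. Points with the same $g$ form a {\it group}, and points with the same $(g,a,j)$ form a {\it cell}. The number $W$ is so large that in our queries no point is served by a center of another group. The input has $\nu Ghbn\gtrsim kGhn$ points, which is $\tilde\Omega(kn_0\delta^{2-z}\eps^{-2})$. We show that every $\eps$-coreset keeps more than half of them.

{\it The centers.} Given $U\subseteq[D_2]$ and $s\in\{0,\dots,D_2\}$, define
$$
e^\pm(y)=\pm\lambda_2(s_U(y)-s)/D_2,\qquad e^0(y)=-\lambda_2/D_2 .
$$
These functions are bounded by $\gamma/4$ in absolute value. Consider a center
$$
\big(c_I;\ D_1^{-1/p}v_{j'};\ u;\ r;\ gW\big),\qquad u\in\{\pm D_2^{-1/p}\mathbf 1_U,\,0\}.
$$
For the two nonzero choices of $u$, the third block contributes a constant in $[0,2]$ plus $\pm\lambda_2s_U(y_i)/D_2$ to the $p$-th power of the distance. For $u=0$ it contributes $\theta_2^p$. So for each $e\in\{e^+,e^-,e^0\}$ we can choose $u$ and $r\ge0$ so that the third and fourth blocks together contribute exactly $3+e(y_i)$. Call this center $(I,j',e)$. The $p$-th power of its distance to the point $(g,a,j,i)$ is
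\begin{equation}\label{eqn:dist}
\dist(x_a,c_I)^p+(1-\theta_1)^p+\lambda_1\frac{\mathrm{ham}(v_j,v_{j'})}{D_1}+3+e(y_i),
\end{equation}
where $\mathrm{ham}$ is the Hamming distance. If $j'=j$ and $a\in I$, then (\ref{eqn:dist}) exceeds $\beta_a+(1-\theta_1)^p+3$ by at most $\gamma/2$. In all other cases it exceeds this value by at least $3\gamma/4$.

{\it The queries.} We will declare $\nu$ groups active. In every other group we open the $h$ centers $(x_a;0;0;0;gW)$, which serve each point within distance $O(\delta)$. For each active group $g$ and each $j\in[b]$ we will choose $U$, $s$ and $I$, and open
$$
(I,j,e^+),\qquad(I,j,e^-),\qquad(I,j,e^0),\qquad([h]\setminus I,j,e^0).
$$
This defines a query $C$ with at most $\nu Gh+4\nu b\le k$ centers. We obtain $C'$ by deleting the third center of each quadruple. Both queries have cost $O(\nu hbn+\nu Ghbn\,\delta^z)=O(\nu hbn)$.

By the comparison after (\ref{eqn:dist}), an active cell $(g,a,j)$ is served by the fourth center of its own quadruple if $a\notin I$, and by the first three if $a\in I$. Now $\min\{e^+(y),e^-(y)\}=-\lambda_2|s_U(y)-s|/D_2$ is at most $e^0(y)$ unless $s_U(y)=s$. So the deletion affects exactly the points with $a\in I$ and $s_U(y_i)=s$. The cost of each such point rises by
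$$
V^{z/p}-(V-\lambda_2/D_2)^{z/p}\gtrsim\delta/D_2,\qquad\text{where }V=\dist(x_a,c_I)^p+(1-\theta_1)^p+3\in[3,6].
$$
This amount is the same for all affected points of a cell.

{\it The error.} Suppose an $\eps$-coreset $w$ omits at least half of the input. Activate the $\nu$ groups with the most omitted points, which together omit at least $\nu hbn/2$. For each cell let $\xi^{g,a,j}\in\REAL^n$ list the values of $w-1$. Its Euclidean norm is at least the number of omitted points of the cell divided by $\sqrt n$. So these norms sum to at least $\nu hb\sqrt n/2$ over the active cells.

Fix an active $g$ and a label $j$. By Claim \ref{claim:codes}, some $U$ satisfies
$$
\sum_a\Big|\sum_i\xi_i^{g,a,j}(-1)^{s_U(y_i)}\Big|\ge\sum_a\|\xi^{g,a,j}\|_2/\sqrt3 .
$$
Split the inner sums according to the $D_2+1$ values of $s_U(y_i)$. For some $s$, the numbers $Z_{g,a,j}=\sum_{i:s_U(y_i)=s}\xi_i^{g,a,j}$ then satisfy $\sum_a|Z_{g,a,j}|\gtrsim\sum_a\|\xi^{g,a,j}\|_2/D_2$. Hence $\sum|Z_{g,a,j}|\gtrsim\nu hb\sqrt n/D_2$ over all active cells. The terms of one sign carry at least half of this sum. For each $(g,j)$, let $I$ be the set of $a$ for which $Z_{g,a,j}$ has that sign. Then
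$$
|\err(C')-\err(C)|\gtrsim\delta\,\nu hb\sqrt n/D_2^2 .
$$
The coreset property bounds the left side by $O(\eps\nu hbn)$. So $\sqrt n\log^2(2n)\gtrsim\delta/\eps$, with a constant independent of $\kappa$. For large $\kappa$ this contradicts the choice of $n$.
\end{proof}

\begin{theorem}(Optimality in Every Metric)\label{thm:tight}
Let $F_M$ be finite, and put $\Gamma(\eps)=\eps^{-2}\sup_{\delta\ge\eps}\delta^{2-z}F_M(\delta)$. If $k\ge10\eps^{-z}F_M(\eps)$ and $D=\lceil\kappa\log(k/\eps)\rceil$, then
$$
\tilde\Omega\big(k\,\Gamma(\kappa\eps)\big)\le N_{k,z}(M\oplus\ell_p^D,\eps)\le\tilde O\big(k\,\Gamma(\eps/\kappa)\big).
$$
\end{theorem}

\begin{proof}
For the lower bound apply Lemma \ref{lem:lower} with $n_0=F_M(\delta)$, for a $\delta$ that nearly attains the supremum.

For the upper bound we check the hypothesis of Lemma \ref{lem:scale}. It suffices to approximate the distances in each of the two factors within $\delta L/2$. In $M$ this takes entropy $O(F_M(\delta/32)\log^2(2m/\delta))$, by Fact \ref{fact:net}. A ball of radius $L$ in $\ell_p^D$ is covered by $(6/\delta)^D$ balls of radius $\delta L/2$. Hence $D\cdot F_M(\delta/32)$ is an entropy bound for $M\oplus\ell_p^D$, and Lemma \ref{lem:sampling} applies.
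\end{proof}

\section{Coresets for $\ell_p$ and Other Norms}\label{sec:norms}

\subsection{Optimal coresets for $\ell_p$}

Let $q=\max\{2,p\}$. In this subsection $M$ is either $\ell_p$, or a metric of negative type, in which case we set $p=1$. Negative type means that $\sqrt{\dist}$ embeds isometrically into Hilbert space.

\begin{lemma}\label{lem:rad}
Let $x_i,a_i\in B(o,L)$ with $\dist(x_i,a_i)\le\eta L$ for $i\in[n]$, where $\eta>0$. Then
$$
\E\sup_{c\in B(o,L)}\sum_i\sigma_i\big(\dist(x_i,c)^p-\dist(a_i,c)^p\big)\lesssim L^p\eta^{p/q}n^{1-1/q}.
$$
\end{lemma}

\begin{proof}
We may assume $L=1$. For $p\le2$ there is a map $\phi$ into Hilbert space with $\phi(o)=0$ and $\dist(x,y)^p=\|\phi(x)-\phi(y)\|^2$ \cite{S38}. The $i$-th difference equals a term independent of $c$, minus $2\langle\phi(x_i)-\phi(a_i),\phi(c)\rangle$. So the expectation is at most $2\,\E\|\sum_i\sigma_i(\phi(x_i)-\phi(a_i))\|\le2\eta^{p/2}\sqrt n$.

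Now let $p>2$, $o=0$ and $\lambda=\eta n^{1-1/p}$. For each coordinate $j$ define
$$
Z_j(t)=\sum_i\sigma_i\big(|x_{ij}-t|^p-|a_{ij}-t|^p\big).
$$
We must bound $\E\sup_c\sum_jZ_j(c_j)$. Since $\E\sum_j Z_j(0)=0$, we may subtract $Z_j(0)$. For $\|c\|_p\le1$,
\begin{align}
\sum_j\big(Z_j(c_j)-Z_j(0)\big)&\le\lambda+\sum_j\big(Z_j(c_j)-Z_j(0)-\lambda|c_j|^p\big)\nonumber\\
&\le\lambda+\sum_j\int_\REAL\big(|Z_j'(t)|-\lambda|t|^{p-1}\big)_+\,dt.\label{eqn:lagrange}
\end{align}
The right side no longer depends on $c$.

Let $e_{ij}=|x_{ij}-a_{ij}|$ and $b_{ij}=|x_{ij}|+|a_{ij}|$. By the mean value theorem, the coefficient of $\sigma_i$ in $Z_j'(t)$ is $O(e_{ij}(b_{ij}+|t|)^{p-2})$. Put
$$
U_j=\Big(\sum_ie_{ij}^2b_{ij}^{2p-4}\Big)^{1/2},\qquad W_j=\Big(\sum_ie_{ij}^2\Big)^{1/2},\qquad\tau_j=\Big(\frac{U_j}{\lambda}\Big)^{\frac1{p-1}}+\frac{W_j}{\lambda}.
$$
By Khintchine's inequality,
$$
\big(\E|Z_j'(t)|^{p+1}\big)^{1/(p+1)}\lesssim U_j+W_j|t|^{p-2}\lesssim\lambda\tau_j(\tau_j+|t|)^{p-2}.
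$$
For $|t|\le\tau_j$, the expected integrand in (\ref{eqn:lagrange}) is therefore $O(\lambda\tau_j^{p-1})$. For $|t|>\tau_j$ we use $(u-\theta)_+\le u^{p+1}/\theta^p$, valid for $u\ge0$ and $\theta>0$, and obtain $O(\lambda\tau_j^{p+1}t^{-2})$. So the $j$-th integral has expectation $O(\lambda\tau_j^p)$.

It remains to show $\sum_j\tau_j^p\lesssim1$. Let $p'=p/(p-1)<2$. By H\"older's inequality,
$$
\sum_jU_j^{p'}\le\sum_{i,j}\big(e_{ij}b_{ij}^{p-2}\big)^{p'}\le\sum_i\|e_{i*}\|_p^{p'}\|b_{i*}\|_p^{(p-2)p'}\lesssim n\eta^{p'}=\lambda^{p'},
$$
and $\sum_jW_j^p\le n^{p/2-1}\sum_{i,j}e_{ij}^p\le n^{p/2}\eta^p\le\lambda^p$.
\end{proof}

\begin{lemma}\label{lem:lpF}
For $\delta\le1/2$ we have $F_M(\delta)\lesssim\delta^{-q}$, and $F_{\ell_p}(\delta)\gtrsim\delta^{-q}$.
\end{lemma}

\begin{proof}
In a $\delta$-shattered set, consider the $n+1$ points whose thresholds lie in $(\tau/2,\tau]$. Call one of them $o$, and keep only the centers that put $o$ below its threshold. These centers and the other $n$ points lie in $B(o,2\tau)$. The $p$-th powers of their distances are shattered with margin $\Omega(\delta L\tau^{p-1})$. Apply (\ref{eqn:rad}), and then Lemma \ref{lem:rad} with all $a_i=o$. The subtracted term $\dist(o,c)^p\sum_i\sigma_i$ adds $O(\tau^p\sqrt n)$, so
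$$
n\,\delta L\tau^{p-1}\lesssim\tau^pn^{1-1/q},\qquad\text{that is,}\qquad n\lesssim(\tau/(\delta L))^q.
$$
Summing $n+1$ over $\tau=L,L/2,\dots$, down to $\delta L$, gives $O(\delta^{-q})$.

For the lower bound with $p\ge2$, take the unit vectors $e_1,\dots,e_n$ and the centers $n^{-1/p}\sum_i\pm e_i$. All distances are at most $2$, and the $p$-th power of the distance to $e_i$ is $1-1/n+(1\mp n^{-1/p})^p$. So these points are $\Omega(n^{-1/p})$-shattered. For $p<2$, embed the example for $p=2$ into $\ell_p$ with distortion close to $1$, using Dvoretzky's theorem.
\end{proof}

\begin{lemma}\label{lem:lpH}
The function $H(R,J,\delta)=\min\{\delta^{-q},\,J+R^{-p}\delta^{-q}\}$ is an entropy bound for $M$.
\end{lemma}

\begin{proof}
The bound $\delta^{-q}$ follows from Corollary \ref{cor:entropy} and Lemma \ref{lem:lpF}. It implies the second bound when $R<4$, so let $R\ge4$. We apply Lemma \ref{lem:scale} with $Y$ the set of admissible centers. For $i\in G(o,L)$ and $c\in Y$ we have $\dist(x_i,a_i)\le L/R$, $x_i,a_i\in B(o,4L)$, and
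$$
\dist(x_i,c)\ge(R-2)\rho_i\ge L_i/4\ge L/4 .
$$
Because of this lower bound, it suffices to approximate $\dist(x_i,c)^p$ within a small constant times $\delta L^p$. Write
$$
\dist(x_i,c)^p=\dist(a_i,c)^p+\big(\dist(x_i,c)^p-\dist(a_i,c)^p\big).
$$
For $c\in B(o,L)$ the first terms are given by at most $J$ numbers in $[0,(5L)^p]$. Rounding them takes entropy $O(J\log(2/\delta))$. By (\ref{eqn:rad}) and Lemma \ref{lem:rad}, the differences shatter $O(R^{-p}\delta^{-q})$ coordinates with margin $\Omega(\delta L^p)$. Fact \ref{fact:net} gives a net for them of entropy $O((1+R^{-p}\delta^{-q})\log^2(2m/\delta))$.
\end{proof}

\begin{theorem}(Strong Coresets for $\ell_p$)\label{thm:lp}
Let $1\le p<\infty$, $q=\max\{2,p\}$ and $1\le z\le q$. For all $k\ge1$,
$$
N_{k,z}(\ell_p,\eps)=\tilde\Theta\Big(k\eps^{-q}+\min\big\{k^{2-\frac2{q+z}}\eps^{-2},\ k\eps^{-q-z}\big\}\Big).
$$
For $z>q$ we have $N_{k,z}(\ell_p,\eps)=\tilde O(k\eps^{-q-z})$, and this is tight for $k\ge\eps^{-q-z}$. {\sc Sample} attains the upper bounds, and those for $p=1$ hold in every metric of negative type.
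\end{theorem}

\begin{proof}
Let $S=\min\{k,\eps^{-q-z}\}^{1-2/(q+z)}$, so that the claimed size is $k\eps^{-2}(\eps^{2-q}+S)$. With $H$ from Lemma \ref{lem:lpH} and $\eps\le\delta\le1/R$, the quantity in Lemma \ref{lem:sampling} satisfies
$$
\delta^2\min\{R^z,k/J\}H(R,J,\delta)\le\min\{\delta^{2-q-z},k\delta^2\}+\delta^{2-q}R^{-p}\min\{R^z,k\}.
$$
The first term is at most $\eps^{2-q-z}$. It is also at most the geometric mean of its two entries with weights $2/(q+z)$ and $1-2/(q+z)$, which is $k^{1-2/(q+z)}$. So it is at most $S$.

If $z\le p$, the second term is at most $\eps^{2-q}$. If $p<z\le q$, then $q=2$, and the second term is at most $\min\{\eps^{-z},k\}^{1-p/z}$. This is at most $S$, because $1-p/z\le1-1/z\le z/(z+2)$ for $z\le2$. Lemma \ref{lem:sampling} now gives the upper bound. The upper bound for $z>q$ follows from Theorem \ref{thm:main} and Lemma \ref{lem:lpF}.

The lower bounds hold for every $z$. Lemmas \ref{lem:converse} and \ref{lem:lpF} give $\Omega(k\eps^{-q})$. Next let $\delta=\kappa\max\{\eps,k^{-1/(q+z)}\}$. If $\delta>1/2$, then $S=O(1)$ and there is nothing more to prove. Otherwise apply Lemma \ref{lem:lower} with $M=\ell_p$ and $n_0=\min\{F(\delta),\lfloor\delta^{-q}\rfloor\}\gtrsim\delta^{-q}$, noting that $k\ge10\delta^{-q-z}$. Since $\ell_p\oplus\ell_p^D$ is isometric to $\ell_p$, we obtain $\tilde\Omega(k\delta^{2-q-z}\eps^{-2})=\tilde\Omega(k\eps^{-2}S)$.
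\end{proof}

For $z>q$ and $k<\eps^{-q-z}$ we do not determine the exact size.

\subsection{Norms for which the dimension stays}

By Theorem \ref{thm:main}, a large shattered set rules out small coresets even for $1$-median at constant accuracy. We give two examples. The second uses locally decodable codes, which were brought into the geometry of normed spaces by Bri\"et, Naor and Regev \cite{BNR12}.

\begin{theorem}\label{thm:norms}
For every $0<\eta\le1/3$ there is a norm on $\REAL^d$, within a factor $1+\eta$ of the Euclidean norm, with $F(\eta/3)=\Omega(d)$.

For every $p\ne2$ there is $\delta>0$ such that the Schatten $p$-norm on $d\times d$ matrices has $F(\delta)=\Omega(\log d)$. If also $p\ne4$, then $F(\delta)\ge\exp(\Omega((\log\log d)^2/\log\log\log d))$ for large $d$.
\end{theorem}

\begin{proof}
For some $n=\Omega(d)$ there are unit vectors $f_I$, $I\subseteq[n]$, orthogonal to $e_1,\dots,e_n$ and with pairwise inner products at most $1/2$ in absolute value. Let
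$$
\|v\|=\max\Big\{\|v\|_2,\ \frac{1+\eta}{\sqrt2}\max_{(i,I):\,i\notin I}|\langle v,e_i-f_I\rangle|\Big\}.
$$
Distinct vectors $e_i-f_I$ have inner product at most $3/2$ in absolute value. So $\|e_i-f_I\|$ equals $\sqrt2$ if $i\in I$, and $(1+\eta)\sqrt2$ otherwise. This proves the first statement.

For the second, take a binary linear code with $n$ message bits and length $d$. Suppose that for each $i$ there are $\Omega(d)$ disjoint sets of $j$ positions, each summing to the $i$-th message bit. Let $X_i$ act as a cyclic shift $\Pi$ on each of these sets, and as zero elsewhere. For each codeword take the center $-\Sigma$, where $\Sigma$ is the diagonal matrix of the codeword written in signs.

The matrix $X_i+\Sigma$ is block diagonal, with blocks $\Sigma(\Sigma\Pi+\mathrm{Id})$ on the chosen sets and entries $\pm1$ elsewhere. On a block, $\Sigma\Pi$ is orthogonal with characteristic polynomial $\omega^j\mp1$, where the sign is given by the $i$-th bit. The singular values of the block are $|1+\omega|$, for the roots $\omega$ of this polynomial. Their $p$-th powers sum to
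$$
2^p\ \text{ or }\ 2\cdot2^{p/2}\quad(j=2),\qquad\qquad2^p+2\ \text{ or }\ 2\cdot3^{p/2}\quad(j=3).
$$
The first pair agrees only at $p=2$. The second agrees at $p=2$ and $p=4$ and nowhere else, since a sum of three exponentials has at most two real zeros. For all other $p$, $\|X_i+\Sigma\|_p^p$ takes two values, both at most $2^pd$, which differ by $\Omega(d)$ and are selected by the $i$-th bit. So $X_1,\dots,X_n$ are $\Omega(1)$-shattered.

The Hadamard code has $j=2$ and $d=2^n$. Efremenko \cite{E12} constructed binary linear $3$-query locally decodable codes of length $\exp(\exp(O(\sqrt{\log n\log\log n})))$. Every such code has, for each $i$, linearly many disjoint sets of at most three positions that sum to the $i$-th bit \cite{KT00,GKST06}. Appending $2d$ positions that are always zero lets us take $j=3$. Other values of $d$ are handled by padding the matrices with zeros.
\end{proof}

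\appendix
\section{Appendix}

\begin{proof}(of Claim \ref{claim:exact})
We adapt the counting argument of \cite{ABCH97}. Among $n_0$ shattered points, some $n\ge n_0/\log(2/\delta)$ have thresholds in a common interval $(\tau/2,\tau]$. Keep these points and scale so that $\tau=1$. For $i\in I$ we have $\dist(x_i,c_I)^p\le(1-\delta)t_i^p\le t_i^p-\gamma$, and for $i\notin I$ we have $\dist(x_i,c_I)^p\ge t_i^p$.

Let $\mathcal A$ be the set of multiples of $\gamma/4$ in $[0,1]$. Encode $c_I$ by a word of length $n$. Its $i$-th letter is $\dist(x_i,c_I)^p$ rounded down to $\mathcal A$ if $i\in I$, and $\infty$ otherwise. For any two of the $2^n$ words there is a position where exactly one has $\infty$. A family of words {\it realizes} a pair $(S,\beta)$, with $S\subseteq[n]$ and $\beta\in\mathcal A^S$, if for each $I\subseteq S$ one of its words equals $\beta$ on $I$ and $\infty$ on $S\setminus I$. A realized pair satisfies the inequalities of the claim, because $\beta_a\le t_a^p-\gamma$. So we need a realized pair with large $S$.

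Let $u=3n|\mathcal A|$. We show by induction that any $u^e$ of the words realize at least $2^e$ pairs. For $e=0$ the empty pair is realized. For $e\ge1$, form at least $u^e/3$ disjoint couples of words. There are a position $i$ and a letter $\beta_i\in\mathcal A$ such that, in at least $u^{e-1}$ couples, one word has $\beta_i$ at position $i$ and the other has $\infty$. This gives two families of at least $u^{e-1}$ words. Each realizes at least $2^{e-1}$ pairs, none of which involves $i$. If both families realize a pair, then their union also realizes its extension by $(i,\beta_i)$. So the union realizes at least $2^e$ pairs.

Take $e=\lfloor n/\log u\rfloor$, and let $h\ge1$ be the largest size of $S$ in a realized pair. There are at most $u^h$ pairs with $|S|\le h$. Hence $h\ge\max\{1,e/\log u\}\gtrsim n/\log^2u$, which proves the claim.
\end{proof}

\begin{proof}(of Claim \ref{claim:codes})
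Uniformly random vectors $v_j$ work with positive probability, by a Chernoff bound and a union bound.

For the second part, identify $\{\pm1\}^{D_2}$ with $\mathbb F_2^{D_2}$, where $2^{D_2}>n^3$. Choose each $y_i$ so that it is nonzero and is not a sum of at most three earlier vectors. Any four of the $y_i$ are then linearly independent, so the signs $(-1)^{s_U(y_i)}$ are uniform and four-wise independent. Thus $Z=\sum_i\xi_i(-1)^{s_U(y_i)}$ has $\E Z^2=\|\xi\|_2^2$ and $\E Z^4\le3\|\xi\|_2^4$. H\"older's inequality gives $\E Z^2\le(\E|Z|)^{2/3}(\E Z^4)^{1/3}$, and the claim follows.
\end{proof}

\end{document}
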